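\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{indentfirst}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\L{\mathbb{L}}
\def\S{\mathbb{S}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\bg{\mathbf{g}}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}

\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}
\newenvironment{proof}{\rm \trivlist \item[\hskip \labelsep{\it
 Proof}:]}{\par\nopagebreak \hfill $\Box$ \endtrivlist}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
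\rule{\textwidth}{1.5pt}\vspace{0.5cm}

{\Large \bf Compact marginally outer trapped surfaces\\[0.3cm]
in $\L^4$ and in every spacetime}\\
\vspace{0.3cm}\rule{\textwidth}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Minkowski spacetime $\L^4$ contains a compact embedded
marginally outer trapped surface of genus $g$ if and only if $g\geq 3$. We
deduce that compact embedded examples exist in every open set of every
spacetime of dimension at least four, and also arbitrarily far from a Kerr
black hole, in the homology class of its horizon. In addition, we show that a
non-constant meromorphic function on a Riemann surface is the hyperbolic Gauss
map of a complete marginally outer trapped immersion into $\L^4$ exactly when
the surface is open, or it is compact of genus $g$ and the function has degree
$g-1$.
\end{abstract}

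\section{Introduction}

In 1965 R. Penrose \cite{Pen} showed that, under natural energy and causality
conditions, a compact spacelike surface whose normal light rays converge forces
the spacetime to be incomplete. The borderline objects are the \emph{marginally
outer trapped surfaces}, or MOTS, along which one of the two families of normal
light rays has zero expansion. Compact MOTS have become the usual quasi-local
substitute for the boundary of a black hole (see \cite{HaEl,AMS,EGP}).

The MOTS of the Minkowski spacetime $\L^4$ also have a place in classical
surface theory. They include the minimal surfaces of $\R^3$, the maximal
surfaces of $\L^3$, and the mean curvature one surfaces of the hyperbolic space
\cite{Bry} and of the de Sitter space. Aledo, G\'alvez and Mira \cite{AGM}, who
call them marginally trapped surfaces, observed that their \emph{hyperbolic
Gauss map} is conformal. They found a Weierstrass-Bryant representation for a
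subclass, and studied its complete members. Local formulas for general MOTS were
later given by Palmer \cite{Pal} and by Anciaux and Godoy \cite{AnGo}.

The first global question about this class is whether it has compact members.
The four classical families have none, and the results available in Relativity
are also negative. Penrose's argument excludes compact MOTS in $\L^4$ that bound
a domain in a Cauchy hypersurface. Mars and Senovilla \cite{MaSe} excluded, in
strictly stationary spacetimes, those whose mean curvature vector is not
identically zero and keeps its time orientation. Carrasco and Mars \cite{CaMa}
excluded bounding MOTS from the exterior regions of static spacetimes, under
energy and barrier assumptions. For these reasons the work on $\L^4$ has turned
to non-compact surfaces (see the discussion in \cite{HaOr}), and compact
examples have been sought in curved spacetimes such as closed cosmological
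models \cite{FHO}. As far as we know, the question itself was undecided, even
for immersed surfaces.

The present paper settles it: \emph{there is a compact embedded MOTS of genus
$g$ in $\L^4$ for every $g\geq3$, and there are no other compact topological
types, even among immersed surfaces.} The examples can be taken real analytic.

The result has two consequences for curved spacetimes. First, \emph{every open
set of every Lorentzian manifold of dimension at least four contains compact
embedded MOTS}. So the existence of such a surface, with no further hypothesis,
gives no information on the gravitational field. Second, \emph{an asymptotically
flat spacetime, for instance that of Schwarzschild or Kerr, contains compact
embedded MOTS that lie arbitrarily far out and are homologous to the large
coordinate spheres}. The theorems that hide MOTS behind the event horizon
\cite{HaEl,Wal} assume that the surface bounds in a spacelike slice, and we see
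that this assumption cannot be weakened to a homological one.

We also solve the problem of prescribing the hyperbolic Gauss map: \emph{a
non-constant meromorphic function $G$ on a Riemann surface $\Sigma$ is the
hyperbolic Gauss map of a complete conformally immersed MOTS in $\L^4$ if and
only if $\Sigma$ is open, or $\Sigma$ is compact of genus $\deg G+1$.} This
determines the conformal types of the compact immersed examples.

We have organized the paper in the following way. Section 2 contains the
topological obstruction and the description of MOTS by a support function. In
Section 3 we construct the embedded examples. We start from explicit singular
spheres, each with two tips, arrange $g-1$ of them so that every tip rests on
another sphere, and replace the contact points by necks. Section 4 transfers the
examples to curved spacetimes. In Section 5 we prescribe the Gauss map by a
different method, based on rapid oscillations. Some elementary inequalities are
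left to an appendix.

\section{Marginally outer trapped surfaces}

Unless otherwise stated, maps are smooth, and manifolds are connected and have
no boundary. Let $\psi:\Sigma\to M$ be a spacelike immersion of codimension two
into a Lorentzian manifold, and let $\ell$ be a nowhere zero null normal field.
The \emph{shape operator} $S$ and the \emph{expansion} $\theta$ of $\ell$ are
given by
$$\la d\psi(SX),d\psi(Y)\ra=\la\nabla_X\ell,d\psi(Y)\ra,\qquad \theta=\tr S .$$

\begin{defi}
The immersion $\psi$ is \emph{marginally outer trapped}, or a \emph{MOTS}, if
$\theta\equiv0$ for some nowhere zero null normal field $\ell$ defined on all of
$\Sigma$.
\end{defi}

Equivalently, the mean curvature vector $\mathbf H$ is everywhere a multiple of
$\ell$, with no condition on the sign of the factor (see \cite{CaMa,HaOr}). In
particular $\la\mathbf H,\mathbf H\ra=0$. The notion is unaffected if the
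ambient metric is multiplied by a positive constant.

We write the points of $\L^4$ as $(t,x)=(t,x_1,x_2,x_3)$, with metric
$\la,\ra=-dt^2+|dx|^2$, and we normalize $\ell=(1,n)$, where $n:\Sigma\to\S^2$.
We identify $\S^2$ with $\C\cup\{\infty\}$ through
$$n=\frac{(2\Re w,\,2\Im w,\,1-|w|^2)}{1+|w|^2}.$$
Then $n$ becomes the \emph{hyperbolic Gauss map}
$G:\Sigma\to\C\cup\{\infty\}$ of \cite{AGM}. Its conformality was noted there,
and the degree count that follows is the one familiar from triply periodic
minimal surfaces \cite{Mee}.

\begin{lem}\label{degree}
Let $\psi:\Sigma\to\L^4$ be a MOTS. Then $\Sigma$ has an orientation for which
$G$ is holomorphic with respect to the induced conformal structure. If $\Sigma$
is compact of genus $g$, then $\deg G=g-1$ and $g\geq3$.
\end{lem}

\begin{proof}
For $X\in T\Sigma$ write $d\psi(X)-dt(d\psi(X))\,\ell=(0,\pi X)$. This defines a
bundle isometry $\pi:T\Sigma\to n^*T\S^2$. Since $d\ell=d\psi\circ S$ modulo
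$\ell$, we have $dn=\pi\circ S$. Orient $\Sigma$ so that $\pi$ reverses
orientation. A trace-free symmetric endomorphism of a plane is either zero, or
conformal and orientation reversing. Hence $G$ is holomorphic.

If $\Sigma$ is compact, comparing Euler numbers through $\pi$ gives
$2-2g=-2\deg G$. If $n$ were constant, the projection of $\psi$ to the plane
$n^\perp\subset\R^3$ would have differential $\pi$ and be a local
diffeomorphism, which is impossible. If $\deg G=1$, then $\Sigma$ would be a
sphere, whereas the formula gives $g=2$. So $g-1=\deg G\geq 2$.
\end{proof}

Next we recall how MOTS are recovered from their Gauss map and a support
function. This is, in a form suited to our purposes, the representation of
\cite{Pal,AnGo}. Let $G=n:\Sigma\to\S^2$ be a local biholomorphism, and give
$\Sigma$ the pullback $d\sigma^2$ of the round metric. For a real function $h$
on $\Sigma$ put
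\begin{equation}\label{Psi}
\Psi[h]=\left(-h-\tfrac12\Delta h,\ \nabla h-\tfrac12(\Delta h)\,n\right),
\qquad \cD h=({\rm Hess}\,h)^{2,0}.
\end{equation}
Thus $\cD h$ is a smooth quadratic differential. As $\Delta n=-2n$, the point
$\Psi[h](p)$ is the only $v\in\L^4$ such that
\begin{equation}\label{char}
h-\la v,(1,n)\ra\ \text{ vanishes at $p$, together with its gradient and its
Laplacian.}
\end{equation}

In the local coordinate $w=G$ we use the function $u=(1+|w|^2)h$, and write
also $\Psi[u]$ for $\Psi[h]$. Let
$$L=(1+|w|^2)(1,n),\qquad k=L_{w\bar w}=(1,0,0,-1).$$
Then $L_{ww}=0$, and the only non-zero products among $L,L_w,L_{\bar w},k$ are
$\la L_w,L_{\bar w}\ra=2$ and $\la L,k\ra=-2$. Condition \eqref{char} says that
the products of $v$ with $L,L_w,k$ are $u,u_w,u_{w\bar w}$. Therefore
\begin{equation}\label{Psiu}
\Psi[u]=\tfrac12\left(u_{\bar w}L_w+u_wL_{\bar w}-u\,k-u_{w\bar w}L\right).
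\end{equation}
Also, $\cD h=u_{ww}\,dw^2/(1+|w|^2)$. We measure quadratic differentials by
$|f\,dw^2|=|f|\,|dw|^2/d\sigma^2$.

\begin{lem}\label{support}
The map $\psi=\Psi[h]$ satisfies
\begin{equation}\label{metric}
\la d\psi,d\psi\ra=|u_{ww}|^2|dw|^2=4|\cD h|^2d\sigma^2 .
\end{equation}
On the set where $\cD h\neq0$ it is a conformal MOTS with hyperbolic Gauss map
$G$.
\end{lem}

\begin{proof}
Differentiating \eqref{Psiu} we get
$2\psi_w=u_{ww}L_{\bar w}-u_{ww\bar w}L$ and
$2\psi_{w\bar w}=-u_{ww\bar w\bar w}L$. The first identity gives \eqref{metric}
and shows that $L$ is normal. The second one shows that $\mathbf H$ is a
multiple of $L$.
\end{proof}

By a \emph{similarity} of $\L^4$ we mean a composition of translations, positive
dilations and proper orthochronous Lorentz transformations. Its linear part acts
on null directions as a M\"obius transformation. The vanishing condition in
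\eqref{char} is preserved by conformal changes of the metric and by
multiplication by positive functions. Hence a similarity takes a map $\Psi[h]$
to a map of the same form, whose Gauss map is $G$ followed by that M\"obius
transformation.

\section{Compact embedded examples}

The following is the main result of the paper. By Lemma \ref{degree}, its
restriction on the genus is necessary.

\begin{teo}[Existence]\label{main}
For every $g\geq3$ there is a compact embedded MOTS of genus $g$ in $\L^4$. It
can be chosen so that it misses the timelike line
$\mathcal T=\{(t,1,1,0):t\in\R\}$ and represents a generator of
$H_2(\L^4\setminus\mathcal T;\Z)\cong\Z$.
\end{teo}

The surfaces will be obtained by removing singularities of the following kind.

\begin{defi}
A point $p$ is a \emph{tip} of $\Psi[h]$ if, after a similarity, $G(p)=0$ and
$u=U(|w|^2)$ near $p$, where $U$ is smooth and $U(0)=U'(0)=0\neq U''(0)$.
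\end{defi}

\begin{pro}\label{glue}
Let $\Sigma_0$ be a compact, possibly disconnected Riemann surface,
$G:\Sigma_0\to\S^2$ a local biholomorphism, and $\psi_0=\Psi[h]$. Assume that
there are distinct points $p_1,q_1,\dots,p_N,q_N\in\Sigma_0$ such that
\begin{enumerate}
\item[{\bf G.1}] each $p_i$ is a tip, and $\cD h\neq0$ away from
$p_1,\dots,p_N$,
\item[{\bf G.2}] $\psi_0(p_i)=\psi_0(q_i)$ and $G(p_i)=G(q_i)$, and
\item[{\bf G.3}] no other pair of distinct points has the same image under
$\psi_0$.
\end{enumerate}
Let $\Sigma$ be obtained from $\Sigma_0$ by replacing, for each $i$, two small
disks around $p_i$ and $q_i$ by an annulus. Then there is a marginally outer
trapped embedding $\Sigma\to\L^4$ that equals $\psi_0$ outside the annuli and
maps the $i$-th annulus into any prescribed neighborhood of $\psi_0(p_i)$.
\end{pro}

\begin{proof}
\emph{Step 1: the neck.} Fix a pair $p_i,q_i$, and let $u_1(w)$, $u_2(w)$ be the
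functions that describe $\psi_0$ near these two points. We normalize
$u_1=U(|w|^2)$ as in the definition of a tip, so that $\psi_0(p_i)=0$. By
{\bf G.2} the functions $u_2$, $(u_2)_w$, $(u_2)_{w\bar w}$ vanish at $0$, and
by {\bf G.1} $(u_2)_{ww}$ does not. After a rotation about the $x_3$-axis and a
dilation we may then assume that
$$u_2=\Re w^2+u_1+e,\qquad e(w)=O(|w|^3).$$
Let $\ep=\pm1$ be the sign of $U''(0)$, and put
$T_1(\sigma)=U'(\sigma)+\sigma U''(\sigma)$. Choose $\rho_0>0$ so small that
$\ep U''>0$ and $\ep T_1'>0$ on $[0,4\rho_0^2]$. For small $\delta>0$ set
$$b=-\ep\delta^2,\qquad w=z+\frac bz .$$
The annulus $\{z\in\C\setminus\{0\}:|w|<2\rho_0\}$ covers the disk
$\{|w|<2\rho_0\}$ twice, with branch points at $z^2=b$. On it we define
\begin{equation}\label{neck}
u=u_0+u_1(w)+\chi(|z|/\delta)\,e(w),\qquad u_0=\Re z^2-2b\log|z|,
\end{equation}
where $\chi$ is a fixed smooth function, equal to $0$ on $[0,2]$ and to $1$ on
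$[3,\infty)$. Since $(u_0)_z=z\,w_z$, we have
\begin{equation}\label{uzero}
(u_0)_w=z,\qquad (u_0)_{w\bar w}=0,\qquad
(u_0)_{ww}=\frac1{w_z}=\frac{z^2}{z^2-b}.
\end{equation}
By \eqref{Psiu}, the map $\psi_\delta=\Psi[u]$ is therefore smooth in $z$, also
at the branch points.

Over a compact subset of $\{0<|w|\leq2\rho_0\}$ the two sheets of the covering
are $z=O(\delta^2)$ and $z=w+O(\delta^2)$. As $\delta\to0$, the function $u$
converges smoothly to $u_1$ on the first sheet and to $u_2$ on the second. Using
a fixed cutoff function, we modify $u$ on $\{\rho_0<|w|<2\rho_0\}$ so that it
equals $u_1$, respectively $u_2$, near $|w|=2\rho_0$. We do this for every $i$,
undo the normalizations, and obtain a map $\psi_\delta:\Sigma\to\L^4$. It
converges smoothly to $\psi_0$ on compact subsets of
$\Sigma_0\setminus\bigcup_i\{p_i,q_i\}$. On each annulus we have
$\delta^2\leq|z|\leq|w|+\delta$, so that in the normalized position
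\begin{equation}\label{small}
|\psi_\delta|\leq C|w|+o(1)
\end{equation}
for the Euclidean norm. Here and below, $C$ denotes positive constants
independent of $\delta$, and $o(1)$ is uniform as $\delta\to0$.

\emph{Step 2: there is $\rho_1>0$ such that, for all small $\delta$, the map
$\psi_\delta$ is an injective spacelike immersion on $\{|w|\leq\rho_1\}$.} We
take $\rho_1<\rho_0/4$ and $\delta<\rho_1$, so that $|z|\leq2\rho_1$ on this
set. The constants $C$ will not depend on $\rho_1$. Consider the following
linear functions of $\psi_\delta$:
$$T=\la\psi_\delta,k\ra=u_{w\bar w},\qquad
X=\la\psi_\delta,L_w(0)\ra=u_w-\bar w\,u_{w\bar w}.$$
For $|z|\leq\delta$ the last term of \eqref{neck} is absent, and so
\begin{equation}\label{inner}
T=T_1(|w|^2),\quad X=z-\bar w|w|^2U''(|w|^2),\quad
u_{ww}=\frac1{w_z}+\bar w^2U''(|w|^2).
\end{equation}
In this region $|w|\leq2\delta^2/|z|$ and $|w_z|\leq2\delta^2/|z|^2$. Hence, if
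$D$ denotes the differential with respect to $z$,
$$|D(X-z)|+|u_{ww}w_z-1|\leq C|w|^2|w_z|\leq C\delta^6/|z|^4 .$$
For $\delta\leq|z|\leq2\rho_1$ we have $|w|\leq2|z|$ and $|w_z|\leq2$. There the
cutoff in \eqref{neck} is a fixed function of $w/\delta$, so the derivatives of
order $j\leq3$ of $\chi e$ with respect to $w,\bar w$ are bounded by
$C|z|^{3-j}$. Thus, in this region,
\begin{equation}\label{outer}
|X-z|\leq C|z|^2,\qquad |T|+|D(X-z)|+|u_{ww}w_z-1|\leq C|z| .
\end{equation}
It follows that, for small $\rho_1$ and $\delta$,
$$|D(X-z)|+|u_{ww}w_z-1|\leq C(\rho_1+\delta^{2/5})\leq\tfrac12\quad
\text{on }\ \mathcal R=\{\delta^{7/5}\leq|z|\leq2\rho_1\}.$$
By \eqref{metric} and continuity, $\psi_\delta$ is a spacelike immersion on
$\mathcal R$, branch points included. Any two points $z,z'$ of a round annulus
are joined in it by a path of length at most $\frac\pi2|z-z'|$. Since
$\pi/4<1$, the function $X$ is injective on $\mathcal R$.

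Consider now a point with $|z|<\delta^{7/5}$ and $|w|\leq\rho_1$. There
$z^2/b=o(1)$, so $w=(b/z)(1+o(1))$ and $|w|\geq\frac12\delta^{3/5}$. By
\eqref{uzero}, \eqref{inner} and our choice of the sign of $b$,
$$u_{ww}=\ep\,\bar w^2\left(|U''(|w|^2)|+\frac{\delta^2}{|w|^4}(1+o(1))\right)
\neq0 .$$
Thus $\psi_\delta$ is a spacelike immersion there as well.

Suppose that this point has the same image as another point $z'$, with
$w'=w(z')$ and $|w'|\leq\rho_1$. At $z$ we have $|T|\geq|w|^2/C$ and
$|z|\leq4\delta^{1/5}|w|^2$, whence
$$T\neq0,\qquad |X|\leq C(\delta^{1/5}+\rho_1)|T| .$$
If $|z'|\geq\delta$, then \eqref{outer} gives $|T|\leq C|X|$ at $z'$, which is a
contradiction for small $\rho_1$ and $\delta$. So $|z'|<\delta$, and
\eqref{inner} applies at both points. As $T_1$ is strictly monotone,
$|w|=|w'|=:\rho$, and then $|z'|\leq2\delta^2/\rho\leq4\delta^{7/5}$. Using
$\bar w=\rho^2z/(z^2+b)$, the equality of the two values of $X$ reads
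$$z-z'=\rho^4U''(\rho^2)\,\frac{(z-z')(b-zz')}{(z^2+b)(z'^2+b)}
=(z-z')\,\frac{\rho^4U''(\rho^2)}{b}\,(1+o(1)).$$
Since $U''/b<0$, this forces $z=z'$. Step 2 is proved.

\emph{Step 3: conclusion.} For small $\delta$ the map $\psi_\delta$ is a
spacelike immersion of $\Sigma$, by Step 2 and the smooth convergence. It is a
MOTS by Lemma \ref{support}, and by continuity at the branch points, where
$\ell$ is still smooth.

Suppose that it fails to be injective for a sequence $\delta\to0$, and choose
pairs of distinct points with equal images. Along a subsequence, each of the two
points either converges to a point of $\Sigma_0\setminus\bigcup_i\{p_i,q_i\}$,
or stays in one annulus with $w\to0$. In the second case its image tends to the
corresponding $\psi_0(p_i)$, by \eqref{small}. So {\bf G.3} leaves two
possibilities. Either both points tend to the same point, near which
$\psi_\delta$ converges in $C^1$ to an immersion, or both lie eventually in the
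same set $\{|w|\leq\rho_1\}$. Neither is possible, and so $\psi_\delta$ is an
embedding. The last assertion of the statement follows from \eqref{small} by
taking $\rho_0$ small.
\end{proof}

The rest of the section is the proof of Theorem \ref{main}.

\vspace{0.2cm}

{\bf The spindle:} take $\Sigma=\S^2$, $G={\rm Id}$ and $h=a(y)$, where $y=n_3$.
Let $e_1,e_2,e_3$ be the canonical basis of $\R^3$. Then \eqref{Psi} gives
$$\Psi[h]=(ya'-a,\ a'e_3)-m\,(1,n),\qquad m=\tfrac12(1-y^2)a'',\qquad
\cD h=a''(\partial y)^2 .$$
Rotational MOTS of this type were classified locally in \cite{HaOr}. We choose
$$a(y)=s-\tfrac32,\qquad s=\sqrt{1+3y^2}\in[1,2],$$
which is, up to a constant, the support function of the ellipsoid with semiaxes
$1,1,2$. Then $a'=3y/s$, $a''=3/s^3$ and $m=(4-s^2)/(2s^3)$, so $\cD h$ vanishes
only at the poles. Near $n=e_3$ we have $u=U(|w|^2)$, with
$U(\sigma)=(1+\sigma)\,a\big(\frac{1-\sigma}{1+\sigma}\big)$ and
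$U''(0)=4a''(1)\neq0$. Subtracting $U(0)+U'(0)|w|^2$ from $u$ amounts to a
translation. Hence this pole is a tip, and by symmetry so is the other one.

We denote by $\cA$ both this map and its image. On $\cA$,
\begin{equation}\label{profile}
\def\arraystretch{2.3}
\begin{array}{rcl}
t&=&\tau(s):=\displaystyle\frac32-\frac1{2s}-\frac2{s^3},\\
|x_3|&=&\zeta(s):=\displaystyle\sqrt{\frac{s^2-1}3}\ \frac{7s^2-4}{2s^3},\\
\sqrt{x_1^2+x_2^2}&=&r(s):=\displaystyle\sqrt{\frac{4-s^2}3}\
\frac{4-s^2}{2s^3}.
\end{array}
\end{equation}
The function $\tau$ increases from $-1$ to $1$, and $r$ decreases from $3/2$ to
$0$, with $r'<0$ on $(1,2)$. The map $\cA$ is injective, because $t$ determines
$|y|$, the coordinate $x_3$ has the sign of $y$, and
$(x_1,x_2)=-m\,(n_1,n_2)$. Its tips and its equator are
\begin{equation}\label{tipsA}
\cA(\pm e_3)=(1,\pm\tfrac32e_3),\qquad \cA(n)=(-1,-\tfrac32n)\quad
\text{if } n_3=0 .
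\end{equation}
By Lemma \ref{ineq} in the Appendix, on $[1,2]$ we have
\begin{equation}\label{in1}
r\leq\tfrac34(1-\tau),\qquad \zeta\geq\tfrac3{13}(1+\tau),\qquad
\min\{r,\zeta\}<1,
\end{equation}
and
\begin{equation}\label{in2}
\zeta\,(1-\tau)>r\,(1+\tau)\qquad\text{for }1<s<2 .
\end{equation}

\vspace{0.2cm}

{\bf Genus three:} let $\cB=\Psi[-a(n_1)]$. This is a spindle with axis $e_1$,
reflected through the origin of $\L^4$. It is injective, it has two tips, and on
it $t=-\tau$, $|x_1|=\zeta$ and $\sqrt{x_2^2+x_3^2}=r$. Moreover,
\begin{equation}\label{tipsB}
\cB(\pm e_1)=(-1,\mp\tfrac32e_1),\qquad \cB(n)=(1,\tfrac32n)\quad
\text{if } n_1=0 .
\end{equation}
By \eqref{tipsA} and \eqref{tipsB}, each tip of either spindle lies on the
equator of the other one, and the two Gauss maps agree there.

These four points are the only common points with $|t|=1$. At a common point
with $|t|<1$ we would have $t=\tau(s)=-\tau(s')$ for some $s,s'\in(1,2)$, and
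$$\zeta(s)=|x_3|\leq r(s'),\qquad \zeta(s')=|x_1|\leq r(s).$$
But the product of the inequalities \eqref{in2} at $s$ and at $s'$ gives
$\zeta(s)\zeta(s')>r(s)r(s')$. So there are no other common points, and
Proposition \ref{glue} applies to $\cA$ and $\cB$. Two spheres joined by four
necks form a surface of genus three.

\vspace{0.2cm}

{\bf Higher genus:} we now attach further spindles to the equator of $\cB$. Let
$O=(-\frac12,0,0,0)$ and $\tilde t=t+\frac12$. For $0<\eta<1/13$ and
$\beta=\sqrt{1-\eta^2}$, consider the similarity
$$\Lambda_\eta(\tilde t,x_1,x_2,x_3)=
(\tilde t+\beta x_2,\ \eta x_1,\ \beta\tilde t+x_2,\ \eta x_3),$$
which fixes $O$. Let $R_\varphi$ be the rotation of angle $\varphi$ about the
$x_1$-axis, which preserves $\cB$, and put
$\cC_{\varphi,\eta}=R_\varphi\Lambda_\eta\cA$. At the tips of this spindle the
Gauss map takes the values $n_\pm=R_\varphi(0,\beta,\pm\eta)$, and the tips are
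located at $t=1$, $x=\frac32n_\pm$. By \eqref{tipsB}, they are the points
$\cB(n_\pm)$.

The spindle $\cC_{\varphi,\eta}$ meets $\cB$ nowhere else. Indeed, by
\eqref{in1}, at a point of $\cC_{\varphi,\eta}$ with parameter $s$ we have
$$1-t\geq1-\tau-r\geq\tfrac14(1-\tau)\geq\tfrac13r,\qquad
|x_1|\leq\eta r\leq3\eta(1-t).$$
On $\cB$, instead, $|x_1|\geq\frac3{13}(1-t)$. As $\eta<1/13$, a common point
has $t=1$. Then $\tau(s)=1$, and the point is a tip.

Next we choose inductively spindles $\cC_j=\cC_{\varphi_j,\eta_j}$ such that
$\cA,\cC_1,\cC_2,\dots$ are pairwise disjoint. The null lines
$\Gamma_\varphi=O+\R\,(1,R_\varphi e_2)$ meet each other only at $O$, and they
sweep out the cone
$$\mathcal K=\{v\in\L^4: x_1=0,\ \la v-O,v-O\ra=0\}.$$
The set $\cA$ does not contain $O$, since $r$ and $\zeta$ have no common zero.
On $\cA$, the quantity $\la v-O,v-O\ra=r^2+\zeta^2-(\tau+\frac12)^2$ is a
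rational function of $s$ whose value at $s=1$ is $2$. For each $s$ there are at
most four points of $\cA$ with $x_1=0$. So $\cA\cap\mathcal K$ is a finite set
that does not contain $O$. The same holds for every $\cC_{\varphi,\eta}$,
because $R_\varphi\Lambda_\eta$ preserves $\mathcal K$ and $O$. Hence there is
$\varphi_j$ such that $\Gamma_{\varphi_j}$ misses the compact set
$\cA\cup\cC_1\cup\dots\cup\cC_{j-1}$. As $\eta\to0$, the map
$\cC_{\varphi_j,\eta}$ converges uniformly to a map into $\Gamma_{\varphi_j}$.
So any sufficiently small $\eta_j$ will do.

The $g-1$ spheres $\cA,\cB,\cC_1,\dots,\cC_{g-3}$ satisfy {\bf G.1}, {\bf G.2}
and {\bf G.3}, with $N=2(g-1)$. Proposition \ref{glue} yields a connected
compact embedded MOTS with Euler characteristic $2(g-1)-2N=2-2g$. It is
orientable, so its genus is $g$.

\vspace{0.2cm}

{\bf The homology class:} consider the half-plane
$\Pi=\{(t,1,1,x_3):t\in\R,\ x_3\geq0\}$, whose boundary is $\mathcal T$. It
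misses $\cB$, since a common point would have $\zeta=1$ and $r\geq1$, against
\eqref{in1}. It misses each $\cC_j$, where $|x_1|\leq\frac32\eta_j<1$. It meets
$\cA$ exactly once, at a point with $r(s)=\sqrt2$ and $x_3>0$, and the
intersection is transversal because $r'(s)\neq0$. All the necks can be placed so
close to $\cB$ that they miss $\Pi$. The final surface then misses $\mathcal T$
and has linking number $\pm1$ with it. This completes the proof of Theorem
\ref{main}. \hfill$\Box$

\begin{remark}
Theorem \ref{main} is consistent with the non-existence results quoted in the
Introduction. If $\mathbf H=f\,(1,n)$ on a compact MOTS, then $2f$ is the
Laplacian of $t$ in the induced metric. So $f$ has mean value zero, and as there
are no compact surfaces with $\mathbf H\equiv0$, it changes sign. Also, by
Penrose's argument and its time reverse, none of our surfaces lies in a
spacelike Cauchy hypersurface of $\L^4$.
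\end{remark}

\section{Curved spacetimes}

A MOTS satisfies one equation, but it can be moved in two normal directions. We
use this freedom to show that compact MOTS in the Minkowski space $\L^d$ survive
any small perturbation of the metric. The two variations of $\theta$ in the
proof are special cases of the formula in \cite{AMS}.

\begin{lem}\label{persist}
Let $\psi_0:\Sigma\to\L^d$, $d\geq4$, be a compact embedded MOTS with null
normal $\ell_0=(1,n)$, and let $V$ be a compact neighborhood of its image. Let
$\bg$ be a Lorentzian metric and $\omega$ a $1$-form on $V$. If $(\bg,\omega)$
is close enough to $(\la,\ra,0)$ in $C^3$, then there is a $\bg$-spacelike
embedding $\psi$, as close to $\psi_0$ in $C^2$ as we wish, with
$$\theta+\omega(\ell)=0 .$$
Here $\ell$ is the $\bg$-null normal close to $\ell_0$ with $dt(\ell)=1$, and
$\theta$ is its expansion. If $\bg$ and $\omega$ are real analytic, then $\psi$
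can be taken real analytic.
\end{lem}

\begin{proof}
In local coordinates, the left hand side of the equation is
$$\Theta(\bg,\omega,\psi)=-\gamma^{ij}\,\bg\big(\partial_i\partial_j\psi+
\Gamma(\partial_i\psi,\partial_j\psi),\ell\big)+\omega(\ell),$$
where $\Gamma$ stands for the Christoffel symbols of $\bg$. The induced metric
$\gamma$ and the normal $\ell$ involve only $\psi$ and its first derivatives.
For $0<\alpha<1$, $\Theta$ is a $C^1$ map from a neighborhood of
$(\la,\ra,0,\psi_0)$ in $C^3\times C^3\times C^{2,\alpha}$ into
$C^{\alpha}(\Sigma)$.

Let $\xi_0$ be the null normal of $\psi_0$ with $\la\xi_0,\ell_0\ra=-1$. The
derivative of $\Theta$ in the direction $f\xi_0$ is $\mathcal Lf$, where
$\mathcal L$ is the Laplacian of $\Sigma$ plus lower order terms. On the other
hand, $\ell_0$ is still normal to $\psi_0+\lambda\phi\,\ell_0$, with shape
operator $(I+\lambda\phi S)^{-1}S$. So the derivative of $\Theta$ in the
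direction $\phi\,\ell_0$ is $-|S|^2\phi$.

The operator $S$ is not identically zero. Otherwise $n$ would be constant, and
we would get a local diffeomorphism $\Sigma\to\R^{d-2}$ as in Lemma
\ref{degree}. Let $\phi_1,\dots,\phi_J$ be a basis of the kernel of the formal
adjoint $\mathcal L^*$. By unique continuation \cite{Aro}, no non-zero element
of this kernel vanishes on the open set $\{S\neq0\}$. Thus the matrix
$\big(\int_\Sigma|S|^2\phi_i\phi_j\big)$ is positive definite. By the Fredholm
alternative, the map
$$C^{2,\alpha}(\Sigma)\times\R^J\to C^\alpha(\Sigma),\qquad
(f,c)\mapsto\mathcal Lf-|S|^2\sum c_j\phi_j$$
is onto, and its kernel is finite dimensional.

We now look for $\psi=\psi_1+f\xi+\sum c_j\xi_j$, and regard
$(\bg,\omega,\psi_1,\xi,\xi_j)$ as parameters close to
$(\la,\ra,0,\psi_0,\xi_0,\phi_j\ell_0)$. The implicit function theorem gives a
small solution $(f,c)$ of $\Theta=0$ for all such parameters. The equation for
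$f$ is quasilinear and elliptic, so $f$ is smooth when the parameters are. In
the analytic case we fix an analytic structure on $\Sigma$ and choose
$\psi_1,\xi,\xi_j$ analytic, by approximation. Then $f$ solves an analytic
elliptic equation, and so it is analytic \cite{Mor}.
\end{proof}

Let $\Sigma_g$ denote the compact orientable surface of genus $g$.

\begin{teo}\label{every}
Let $M$ be a Lorentzian manifold of dimension $d\geq4$, and let $g\geq3$. Every
non-empty open subset of $M$ contains a compact embedded MOTS, diffeomorphic to
$\Sigma_g$ if $d=4$ and to $\Sigma_g\times\S^{d-4}$ if $d>4$. If $M$ is real
analytic, the MOTS can be taken real analytic.
\end{teo}

\begin{proof}
We first find a smooth example in $\L^d$. For $d=4$ this is Theorem \ref{main}.
For $d>4$ and large $R$, apply Lemma \ref{persist} to that surface, with the
flat metric and $\omega=(d-4)\,dx_3/(R+x_3)$. If $(t,x_1,x_2,x_3)$ is the
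resulting embedding, consider
$$\Sigma_g\times\S^{d-4}\to\L^3\times\R^{d-3}=\L^d,\qquad
(p,v)\mapsto\big(t,x_1,x_2,(R+x_3)\,v\big).$$
In these polar coordinates the metric of $\L^d$ is
$\la,\ra+(R+x_3)^2|dv|^2$. So this map is a spacelike embedding, and its
expansion is $\theta+\omega(\ell)=0$.

Now take coordinates centered at a point of the given open set, such that the
coefficients $\bg_{\mu\nu}(0)$ of the metric are those of $\L^d$. As
$\lambda\to0$, the metrics with coefficients $\bg_{\mu\nu}(\lambda\,\cdot)$
converge smoothly to $\la,\ra$ on compact sets. By Lemma \ref{persist} with
$\omega=0$, for small $\lambda$ they admit an embedded MOTS $\psi$ close to the
example above, which is analytic if the metric is. Then $\lambda\psi$ is a MOTS
of $M$, and it lies in the given open set.
\end{proof}

The bound $d\geq4$ is optimal. Indeed, for a curve in $\L^3$ the equation
$\theta=0$ means that $S=0$, and we have seen that this excludes compactness.

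If we enlarge the examples instead of shrinking them, we obtain the following.

\begin{teo}\label{far}
Let $(M,\bg)$ be a spacetime that contains a region
$\R\times\{x\in\R^3:|x|>R_0\}$ in which
$$|x|^j\,\big|\partial^j(\bg-\la,\ra)\big|\to0\quad\text{as }|x|\to\infty,
\qquad 0\leq j\leq3,$$
uniformly in $t$. Then, for all $R>R_0$ and $g\geq3$, the region $\{|x|>R\}$
contains a compact embedded MOTS of genus $g$ that is homologous there to the
coordinate spheres. In particular, this holds in the exterior of every
Schwarzschild or Kerr black hole.
\end{teo}

\begin{proof}
Translate the surface of Theorem \ref{main} so that $\mathcal T$ becomes the
axis $\{x=0\}$. As $\lambda\to\infty$, the metrics with coefficients
$\bg_{\mu\nu}(\lambda\,\cdot)$ converge to $\la,\ra$ in $C^3$ on compact sets
that miss the axis. For large $\lambda$, Lemma \ref{persist} gives an embedded
MOTS $\psi$ for these metrics. It stays at a fixed positive distance from the
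axis and links it once. Then $\lambda\psi$, suitably oriented, is the required
surface.
\end{proof}

\section{Completeness and the Gauss map}

The Gauss map of a complete minimal surface in $\R^3$ is either constant or
omits at most four values \cite{Fuj}. The same is true for the hyperbolic Gauss
map of a complete surface of mean curvature one in hyperbolic space \cite{Yu}.
For MOTS, the only restriction on a non-constant Gauss map is the one found in
Lemma \ref{degree}.

\begin{teo}[Prescribed Gauss map]\label{gauss}
Let $G$ be a non-constant meromorphic function on a Riemann surface $\Sigma$.
There is a complete conformal marginally outer trapped immersion
$\Sigma\to\L^4$ with hyperbolic Gauss map $G$ if and only if either $\Sigma$ is
open, or $\Sigma$ is compact of genus $g$ and $\deg G=g-1$.
\end{teo}

In view of Lemma \ref{support}, we need functions whose trace-free Hessian has
no zeros. Rapidly oscillating, doubly periodic functions with this property are
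the basis of the smooth counterexamples to the Carath\'eodory and Loewner
conjectures announced by Alp\"oge, who credits J.-P. Smith, and simplified by
Ando and Umehara (see \cite{AnUm}). We use oscillations of a related kind, but
with small amplitude, and we iterate them in the spirit of convex integration
\cite{Gro}. The essential point is that each step increases the modulus by a
definite factor.

\begin{lem}\label{step}
There is an absolute constant $c_0>0$ with the following property. Let $M$ be a
Riemann surface with a conformal metric, $Q$ a smooth nowhere zero quadratic
differential on $M$, $\rho:M\to[0,1]$ a smooth function with compact support,
and $\ep>0$. Then there is a smooth real function $v$, supported in $\supp\rho$,
such that
$$|Q+\cD v|^2\geq(1+c_0\rho^2-\ep)\,|Q|^2 .$$
\end{lem}

\begin{proof}
Near any point, choose a smooth $(1,0)$-form $\omega$ with $\omega^2=iQ$. The
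real $1$-forms $\Re\omega$ and $\Re(i\omega)$ have no zeros, so they admit local
integrating factors. Hence on a small neighborhood there are real functions
$x,y,\alpha,\beta$ with
$$\partial x=\alpha\,\omega,\qquad\partial y=i\beta\,\omega,\qquad
|\alpha-1|<\tfrac1{10},\quad|\beta-1|<\tfrac1{10}.$$
Cover $\supp\rho$ by finitely many open sets $V_j$, each contained in such a
neighborhood, and labelled by numbers $k_j\in\{1,2,3\}$ so that different sets
with the same label are disjoint. For instance, take the open stars of the
vertices in the barycentric subdivision of a fine triangulation. Let
$x_j,y_j,\alpha_j,\beta_j$ be the functions $x,y,\alpha,\beta$ on $V_j$,
multiplied by $k_j$. Choose $\chi_j\in C_c^\infty(V_j)$ with $0\leq\chi_j\leq1$
and $\sum\chi_j^2=1$ on $\supp\rho$. For $\lambda>0$ put
$$A=\sum\chi_j\cos\lambda x_j,\qquad B=\sum\chi_j\cos\lambda y_j,\qquad
F=(A^2-\tfrac12)(B^2-\tfrac12)-AB .$$
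These functions satisfy the identity
\begin{equation}\label{identity}
(A+B)^2+2F=\tfrac12+2A^2B^2\geq\tfrac12 .
\end{equation}

On $\supp\rho$ we have
$$A^2-\tfrac12=\tfrac12\sum_j\chi_j^2\cos2\lambda x_j+
\sum_{j<l}\chi_j\chi_l\big(\cos\lambda(x_j+x_l)+\cos\lambda(x_j-x_l)\big).$$
On overlaps the forms $\omega$ agree up to sign, and the labels are different.
So each of the phases $x_j$, $2x_j$, $x_j\pm x_l$ has $(1,0)$-differential
$p\,\omega$, with $p$ real and $\frac12\leq|p|\leq7$. The same holds for the
phases in $B$ and $B^2-\frac12$, with $i\omega$ in place of $\omega$.
Multiplying out, we obtain on $\supp\rho$ a finite expansion
$$F=\sum_\nu f_\nu\cos\lambda\phi_\nu,\qquad
\partial\phi_\nu=(p_\nu+iq_\nu)\,\omega,\qquad
\tfrac12\leq|p_\nu|,|q_\nu|\leq7 .$$
Here $f_\nu$ and $\phi_\nu$ do not depend on $\lambda$, and $f_\nu$ has compact
support in the domain of $\phi_\nu$. Since no point lies in more than three sets
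$V_j$, the sum $\sum|f_\nu|$ is bounded by an absolute constant. Moreover,
$$(\partial x_j)^2=i\alpha_j^2Q,\qquad(\partial y_j)^2=-i\beta_j^2Q,\qquad
(\partial\phi_\nu)^2=\kappa_\nu Q,$$
where $\kappa_\nu=-2p_\nu q_\nu+i(p_\nu^2-q_\nu^2)$ satisfies
$|\Re\kappa_\nu|\geq\frac12$ and $|\Im\kappa_\nu|\leq49$.

Let $s=s_0\rho$, for a constant $s_0>0$ to be fixed, and define
$$v=-\frac{s}{\lambda^2}\sum_j\chi_j\left(\frac{\cos\lambda x_j}{\alpha_j^2}
-\frac{\cos\lambda y_j}{\beta_j^2}\right)
-\frac{s^2}{\lambda^2}\sum_\nu\frac{f_\nu\cos\lambda\phi_\nu}{\Re\kappa_\nu}.$$
For fixed $\phi$ and fixed compactly supported $f$ we have
$\cD(-\lambda^{-2}f\cos\lambda\phi)=f\cos(\lambda\phi)(\partial\phi)^2+
O(1/\lambda)$. Therefore
$$Q+\cD v=\big(1+is(A+B)+s^2(F+iE)\big)\,Q+O(1/\lambda),$$
where $E$ is real and bounded by an absolute constant. By \eqref{identity}, the
squared modulus of the factor that multiplies $Q$ is at least
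$1+\frac12s^2-Cs^3$, with $C$ absolute. We take $s_0=1/(4C)$ and $c_0=s_0^2/4$,
and then $\lambda$ large.
\end{proof}

\begin{lem}\label{large}
Let $M$ and $Q$ be as in Lemma \ref{step}. Let $\mu:M\to[0,\infty)$ be
continuous, and let $W$ be an open set containing $\supp\mu$. Then there is a
smooth real function $v$, vanishing outside $W$, such that $|Q+\cD v|>\mu$ on
$M$.
\end{lem}

\begin{proof}
Choose compact sets $K_1,K_2,\dots$ that cover $\supp\mu$, and functions
$\rho_j\in C^\infty_c(W)$ with values in $[0,1]$, such that $\rho_j=1$ on $K_j$
and the supports form a locally finite family in $M$. Put $Q_0=Q$. Given
$Q_{j-1}$, apply Lemma \ref{step} repeatedly with $\rho=\rho_j$. The constant
$c_0$ does not depend on the differential, so we can fix first the number of
repetitions, and then $\ep$, in such a way that the result
$Q_j=Q_{j-1}+\cD v_j$ satisfies
$$|Q_j|>2\mu\ \text{ on }K_j,\qquad
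|Q_j|\geq(1-2^{-j-1})|Q_{j-1}|\ \text{ on }M .$$
The sum $v=\sum v_j$ is locally finite, and $|Q+\cD v|\geq\frac12|Q_j|>0$ for
every $j$. The claim follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{gauss}}: The condition is necessary by Lemma
\ref{degree}. For the converse, let $Z$ be the discrete set of branch points of
$G$, and give $M=\Sigma\setminus Z$ the metric $d\sigma^2$.

Let $p\in Z$. After a rotation of $\S^2$, there is a coordinate $z$ centered at
$p$ in which $G$ is $w=z^m$. Take there $u=\Re z^{m+1}$, and let $h_0$ be the
corresponding support function. With $c=(m+1)/(2m)$ we have $u_w=cz$ and
$u_{w\bar w}=0$. By \eqref{Psiu} and \eqref{metric}, the map $\Psi[h_0]$ extends
across $p$ as a conformal MOTS with metric $c^2|dz|^2$ and Gauss map $G$.
Besides,
\begin{equation}\label{branch}
\cD h_0=\frac{c\,dz\,dw}{1+|w|^2}.
\end{equation}
We fix a smooth function $h_0$ on $M$ that has this form near each point of $Z$.

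Let $K_\Sigma$ and $K_{\S^2}$ be the canonical bundles, and put
$\mathcal E=K_\Sigma\otimes G^*K_{\S^2}$. The product of a section of
$\mathcal E$ with $dG$ is a quadratic differential. By \eqref{branch}, near each
$p\in Z$ we have $\cD h_0=\varsigma_p\,dG$, where $\varsigma_p$ is a smooth
local section of $\mathcal E$ that does not vanish at $p$. The bundle
$\mathcal E$ is smoothly trivial, either because $\Sigma$ is open or because its
degree is $2g-2-2\deg G=0$. Let $\varsigma$ be a nowhere zero section. The
quotient $\varsigma_p/\varsigma$ has a logarithm on a disk around $p$. Cutting
off these logarithms, we can modify $\varsigma$ so that it equals $\varsigma_p$
near each $p$ and still has no zeros. Then $Q=\varsigma\,dG$ has no zeros on
$M$, and $P=Q-\cD h_0$ vanishes near $Z$.

Choose a smooth proper function $f:\Sigma\to[0,\infty)$ that is constant near
each point of $Z$. By Lemma \ref{large} there is a function $v$ that vanishes
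near $Z$ and satisfies $|Q+\cD v|>|P|+|\nabla f|$ on $M$. For $h=h_0+v$ we get
$$|\cD h|=|Q+\cD v-P|>|\nabla f|\geq0 .$$
By Lemma \ref{support} and the choice of $h_0$, the map $\psi=\Psi[h]$ extends
to a conformal marginally outer trapped immersion of $\Sigma$ with Gauss map
$G$. Finally, \eqref{metric} gives $\la d\psi,d\psi\ra\geq df^2$. As $f$ is
proper, $\psi$ is complete. \hfill$\Box$

\begin{cor}
A compact Riemann surface of genus $g$ admits a conformal marginally outer
trapped immersion into $\L^4$ if and only if it carries a non-constant
meromorphic function of degree $g-1$. In particular:
\begin{enumerate}
\item a surface of genus three admits one if and only if it is hyperelliptic;
\item a hyperelliptic surface of genus $g\geq2$ admits one if and only if $g$ is
odd;
\item a general surface of genus $g\geq4$ admits one.
\end{enumerate}
\end{cor}

\begin{proof}
The criterion follows from Lemma \ref{degree} and Theorem \ref{gauss}, since it
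is unchanged when the orientation is reversed. The first item is then immediate.
For the others we use standard facts from \cite{ACGH}. On a hyperelliptic
surface, every meromorphic function of degree at most $g$ is a rational function
of the one of degree two, and this gives the second item. On a general surface
of genus $g\geq4$, the Brill-Noether variety $W^1_{g-1}$ has dimension $g-4$,
while $W^1_{g-2}$ is empty or has dimension $g-6$. The elements of $W^1_{g-1}$
with a base point thus form a set of dimension at most $g-5$. Any other element
provides a function of degree $g-1$.
\end{proof}

\begin{remark}
The surfaces of Theorem \ref{gauss} may have self-intersections. We do not know
which conformal types are realized by compact embedded MOTS in $\L^4$.
\end{remark}

\section*{Appendix}

We prove here the estimates for the profile of the spindle that were used in
Section 3.

\begin{lem}\label{ineq}
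The functions $\tau,\zeta,r$ in \eqref{profile} satisfy \eqref{in1} and
\eqref{in2}.
\end{lem}

\begin{proof}
The inequalities \eqref{in1} are clear at $s=1$ and $s=2$, so let $1<s<2$. We
have
$$1+\tau=\frac{(s-1)(5s^2+4s+4)}{2s^3},\qquad
1-\tau=\frac{(2-s)(s^2+s+2)}{2s^3},$$
and therefore
$$\frac r{1-\tau}=\sqrt{\frac{4-s^2}3}\ \frac{s+2}{s^2+s+2},\qquad
\frac\zeta{1+\tau}=\sqrt{\frac{s+1}{3(s-1)}}\ \frac{7s^2-4}{5s^2+4s+4}.$$
In the first expression the square root is at most $1$, and the fraction is at
most $3/4$ because $3s^2-s-2\geq0$. In the second one the square root is at
least $1$, and the fraction is at least $3/13$ because $76s^2-12s-64\geq0$.

If $s^2\geq3/2$, then $r\leq(4-s^2)/(2s^3)<1$. If $s^2<3/2$, then
$\zeta\leq\sqrt{3(s^2-1)}/s<1$. This proves \eqref{in1}.

Finally, put $p=s-1\in(0,1)$. The quotient of the two expressions above is
$$\frac{\zeta(1-\tau)}{r(1+\tau)}=\sqrt{\frac{2+p}{p(1-p)(3+p)}}\ \
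\frac{12+65p+73p^2+35p^3+7p^4}{39+55p+29p^2+5p^3}.$$
The last fraction exceeds $p+\frac3{10}$, as one sees by comparing its numerator
term by term with
$$(p+\tfrac3{10})(39+55p+29p^2+5p^3)=11.7+55.5p+63.7p^2+30.5p^3+5p^4 .$$
Since $(2+p)/(3+p)\geq2/3$, it is enough to check that
$(p+\frac3{10})^2>\frac32p(1-p)$. This is the inequality $250p^2-90p+9>0$, which
holds because the discriminant is $-900$. So \eqref{in2} is proved.
\end{proof}

\end{document}
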